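\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}
\newcommand{\CI}{\mathcal I}\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}\newcommand{\CT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Weyl bound for $\rm GL(2)$ twisted by characters of cube-full conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic or Maass newform of any level and nebentypus, and let $\chi$ be a primitive character whose conductor $q$ is prime to the level. We prove that $L(1/2+it,f\otimes\chi)\ll_{f,\eps}(q(1+|t|))^{1/3+\eps}$ for every cube-full $q$, with no dependence on the primes dividing $q$, and also for a positive proportion of the squarefree $q$. For arbitrary $q$ we obtain one bound that has Weyl strength in $t$ and in the cube-full part of $q$, and Burgess strength in the rest of $q$.
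\end{abstract}
\maketitle

\section{Introduction and statement of result}

Fix a holomorphic or Maass cuspidal newform $f$ of level $M$ and nebentypus $\psi$, with Hecke eigenvalues $\lambda(n)$. For a primitive character $\chi$ modulo $q$ with $(q,M)=1$, put
\[
L(s,f\otimes\chi)=\sum_{n\ge1}\lambda(n)\chi(n)n^{-s}\qquad(\mathrm{Re}\,s>1).
\]
We seek estimates $L(1/2+it,f\otimes\chi)\ll_{f,\eps}(q(1+|t|))^{\theta+\eps}$. The exponents $\theta=1/2$, $3/8$ and $1/3$ are those of convexity, Burgess and Weyl.

For $q=1$ the Weyl exponent goes back to Good \cite{Good} and Jutila \cite{Jut}. It holds at every level by Booker, Milinovich and Ng \cite{BMN} and Aggarwal \cite{Agg}. In level one, Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} have lowered it by $1/174$. Less is known when $q$ varies. The Burgess exponent in $q$ is due to Bykovski\u\i\ \cite{Byk} and Blomer and Harcos \cite{BH}; see also \cite{AHLS}, and \cite{Yang} for the hybrid aspect. Cubic moments give the Weyl exponent for self-dual twists \cite{CI} and for Dirichlet $L$-functions \cite{PY}, but they do not apply to a fixed cusp form and a general $\chi$. For $q=p^e$, Blomer and Mili\'cevi\'c \cite{BM} reached the Weyl exponent at the cost of a power of $p$, and Gao, Luo and Qi \cite{GLQ} proved a hybrid version whose constant depends on $p$. Munshi and Singh \cite{MS} obtained uniformity in $p$ when $3\mid e$. These arguments need a divisor of $q$ of size $q^{1/3}$, which moduli such as $p^4$ and $p^5$ do not have.

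We show that a considerably smaller divisor is enough. An amplifier makes up the difference, and its cost is recovered by the following elementary inequality.

\begin{Lemma}\label{CS}
Let $\CM(m,n)$ be finitely supported. Suppose that for each $m$ there are at most $H$ values of $m'$ for which the supports of $\CM(m,\cdot)$ and $\CM(m',\cdot)$ meet. Then
\[
\Big|\sum_{m,n}\beta_m\gamma_n\CM(m,n)\Big|^4\le H\,\|\beta\|_4^4\,\|\gamma\|_2^4\,\CT,
\]
where
\[
\CT=\sum_{m_1,m_2,n_1,n_2}\CM(m_1,n_1)\overline{\CM(m_2,n_1)}\CM(m_2,n_2)\overline{\CM(m_1,n_2)}.
\]
\end{Lemma}
\begin{proof}
Put $G(m,m')=\sum_n\CM(m,n)\overline{\CM(m',n)}$, so that $\CT=\sum|G(m,m')|^2$. By Cauchy--Schwarz, the square of the sum is at most $\|\gamma\|_2^2\sum\beta_m\overline{\beta_{m'}}G(m,m')$. Apply Cauchy--Schwarz again, and note that $\sum|\beta_m\beta_{m'}|^2\le H\|\beta\|_4^4$ when the sum is restricted to $G(m,m')\ne0$.
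\end{proof}

Write $q=q_1q_2q_3$, where $q_1$, $q_2$, $q_3$ are the products of the prime powers $p^e\|q$ with $e=1$, $e=2$, $e\ge3$ respectively. Choose a divisor $r_1$ of $q_1$, and set
\begin{equation}\label{param}
r_3=\prod_{p^e\|q_3}p^{\lfloor e/3\rfloor},\qquad \Delta=\frac{q_3}{r_3^3},\qquad X_1=\frac{q_1}{r_1},\qquad r=r_1q_2^{1/2}r_3 .
\end{equation}
Let $V$ be supported in $[1,2]$ with $V^{(j)}\ll_j1$, and define
\[
S(N)=\sum_{n\ge1}\lambda(n)\chi(n)n^{-it}V(n/N).
\]
We may assume that $t\ge t_0$ for a large constant $t_0$. Indeed, conjugation changes the sign of $t$, and a bounded change of $t$ can be absorbed into $V$. Put
\[
Q=qt,\qquad K=t^{2/3},\qquad X=Kq/r=X_1q_2^{1/2}(q_3t)^{2/3}\Delta^{1/3}.
\]
The approximate functional equation \cite[Theorem 5.3, Proposition 5.4]{IK} and a partition of unity give
\begin{equation}\label{afe}
L(1/2+it,f\otimes\chi)\ll 1+Q^\eps\sup_{N\le Q^{1+\eps}}\sup_V|S(N)|N^{-1/2}.
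\end{equation}
Implied constants depend only on $f$ and $\eps$, and $\eps$ may change from line to line. We write $e(x)=e^{2\pi ix}$.

\begin{Proposition}\label{main prop}
For $N\le Q^{1+\eps}$ and $1\le L\le Q^{1/3}$ we have
\[
\frac{|S(N)|^2}{N}\ll Q^\eps\Big(\frac XL+\frac{QL^{1/2}}{X^{1/2}}\,\Theta(L^2)^{1/4}\Big),\qquad
\Theta(Y)=1+\frac{Y}{\Delta X_1^{1/2}}+\frac{X_1^{1/2}}{r_1^2}.
\]
\end{Proposition}

First take $r_1=1$ and $L=\Delta^{1/3}q_1^{1/4}$. Then $\Theta(L^2)\ll q_1^{1/2}$, and both terms are $O((q_1q_2)^{3/4}(q_3t)^{2/3})$. Next suppose that $q_2=1$ and $q_1^{1/5}\le r_1\le q_1^{1/3}$, and take $L=XQ^{-2/3}=(\Delta q_1)^{1/3}/r_1$. Then $\Theta(L^2)\ll1$, and both terms are $O(Q^{2/3})$. Together with \eqref{afe}, these two choices prove our main result.

\begin{Theorem}\label{main theorem}
Let $f$ be a holomorphic or Maass cuspidal newform of level $M$ and any nebentypus. For every primitive character $\chi$ of conductor $q$ prime to $M$, and every real $t$,
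\[
L(1/2+it,f\otimes\chi)\ll_{f,\eps}(q(1+|t|))^{1/3+\eps}(q_1q_2)^{1/24}.
\]
In particular, the Weyl bound
\begin{equation}\label{weyl}
L(1/2+it,f\otimes\chi)\ll_{f,\eps}(q(1+|t|))^{1/3+\eps}
\end{equation}
holds for all cube-full $q$. It also holds whenever $q_2=1$ and $q_1$ has a divisor in $[q_1^{1/5},q_1^{1/3}]$.
\end{Theorem}

The last condition holds for a positive proportion of all moduli. One would like \eqref{weyl} for every $q$, and we fall short of this: for $q=p$ or $p^2$ the theorem has only the Burgess exponent in $q$. For $q=1$ it gives the theorem of \cite{Agg}, and it does not improve on \cite{HMSS}.

The framework of the proof is borrowed. Amplification is due to Duke, Friedlander and Iwaniec \cite{DFI}, and we use it in the geometric form of Iwaniec and Sarnak \cite{IS}. Enlarging the level, and the resulting determinant equation, come from \cite{Byk,BH}. Unipotent translates as test vectors are as in \cite{MV}. Shifting by a divisor of the modulus is Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}. The point of this paper is to treat the off-diagonal as a single form in the amplifier variable and the two products in the determinant, and to estimate it with Lemma \ref{CS}.

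\section{Proof sketch}

Take $q=p^5$ with $t$ bounded, so that $r=p$ and $X\asymp p^4$. View $f$ as a form of level $X$, and apply an amplifier of length $L$. With $Y=L^2$, this leads to integer matrices with $AD-BC=p^2y$ and $y\asymp Y$. Collecting them according to $m=AD$ and $n=BC$, we get roughly
\[
\frac{|S(N)|^2}{N}\ll\frac{p^4}{L}+\frac{p}{L^3}\Big|\sum_{y\asymp Y}\ \sum_{\substack{m-n=p^2y\\ m,n\ll p^2Y}}\alpha_y\beta_m\gamma_n\,K_p(m,n)\Big|.
\]
Here $\alpha,\beta,\gamma$ are essentially bounded, and $K_p$ is a normalized character sum modulo $p^4$. Absolute values give $p^4/L+p^3L$. The Weyl bound requires $L=p^{2/3}$ and a further saving of $Y^{1/4}$.

Lemma \ref{CS} removes $\beta$ and $\gamma$. Its diagonal terms allow exactly the saving $Y^{1/4}$. In the other terms we must save $Y$ in a sum over $m$ of a product of four values of $K_p$. On a residue class modulo $p^2$, which contains about $Y$ values of $m$, this product is a combination of boundedly many additive characters. As the class varies, their frequencies spread out modulo $1$. So the geometric series are essentially bounded on average, and we save $Y$.

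In general, primes dividing $q_3$ are treated in this way, and primes dividing $X_1$ by Deligne's theorem. At the remaining places, including the real one, we need only the size of the kernel and the scale on which it varies.

\section{Preliminaries on automorphic forms}

\subsection{Smooth vectors}
Let $G={\rm SL}_2(\R)$, $\mathbf n(x)=\mat1x01$ and $\mathbf a(y)=\mat{y^{1/2}}00{y^{-1/2}}$. A real matrix of positive determinant is regarded as an element of $G$ after scaling. Let $\pi$ be the space of smooth vectors attached to $f$. Its elements are functions on $G$ with $F(\gamma g)=\psi(d)F(g)$ for $\gamma=\mat abcd\in\Gamma_0(M)$, and
\begin{equation}\label{fourier}
F(\mathbf n(x)\mathbf a(y))=\sum_{n\ne0}\lambda(|n|)|n|^{-1/2}W_F(ny)e(nx).
\end{equation}
We use three standard properties of the Kirillov model \cite{JL}. Every $W\in C_c^\infty(\R_{>0})$ equals $W_F$ for some $F\in\pi$. The norm $\|F\|^2$ is a fixed multiple of $\int|W_F(y)|^2dy/|y|$. The Lie algebra acts on $W_F$ by differential operators. Hence if $W_F$ is supported in $[1,2]$ and has bounded derivatives, every fixed derivative of $F$ has norm $O(1)$.

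Call a function on $G$ \emph{admissible} if it has the form $\mat abcd\mapsto K\phi(a,b,Kc)$, where $\phi$ has $C^{10}$-norm $O(1)$ and is supported where all of $|a-1|$, $|b|$, $K|c|$ are at most $1/2$.

\begin{Lemma}\label{smoothing}
Let $W_F$ be supported in $[1,2]$ with bounded derivatives. Then $F$ is a sum of eight functions $g\mapsto\int_G\varphi(g')F'(gg')dg'$. In each of them $F'\in\pi$, $\|F'\|\ll1$, $\varphi\in C_c(G)$, and the function $k(g)=\int_G\overline{\varphi(gg')}\varphi(g')dg'$ is admissible.
\end{Lemma}
\begin{proof}
Cutting off $x_+^{11}/11!$ smoothly, we write the Dirac measure as $\phi_0+\phi_1^{(12)}$, where $\phi_0,\phi_1\in C^{10}(\R)$ have small fixed support. For $Z$ in the Lie algebra this gives
\[
F(g)=\int\phi_0(x)F(ge^{xZ})dx+\int\phi_1(x)(Z^{12}F)(ge^{xZ})dx .
\]
Apply this with $Z=K^{-1}\mat0010$, $\mat100{-1}$ and $\mat0100$ in turn. The resulting functions $\varphi$ are admissible and have small support. In the coordinates $(a,b,Kc)$, multiplication near the identity is smooth uniformly in $K\ge1$, and Haar measure is $K^{-1}$ times a fixed smooth measure. So $k$ is admissible.
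\end{proof}

\subsection{Hecke operators}
Let $\Gamma=\Gamma_0(Mq/r)$. For $(y,qM)=1$, let $\Gamma(y)$ be the set of integer matrices $\mat abcd$ of determinant $y$ with $Mq/r\mid c$. On $L^2(\Gamma\backslash G,\psi)$ define
\[
T_yH(g)=y^{-1/2}\sum_{\gamma\in\Gamma\backslash\Gamma(y)}\psi(a)H(\gamma g).
\]
Then $T_y$ acts on $\pi$ by $\lambda(y)$. For primes $l,l'\nmid qM$ we have $T_l^*=\overline\psi(l)T_l$ and $T_lT_{l'}=T_{ll'}+\psi(l)1_{l=l'}$.

Rankin--Selberg theory gives $\sum_{n\le x}|\lambda(n)|^2\ll x$, and the prime number theorem for $f\times\bar f$ gives $\sum_{L<l\le2L}|\lambda(l)|^2\gg L/\log L$ for large $L$. The symmetric square lift \cite{GJ} gives $\sum_{n\le x}|\lambda(n)|^4\ll x^{1+\eps}$. By H\"older's inequality, if $Q$ is large and $L\ge Q^\eps$, then
\begin{equation}\label{amp}
\sum_{L<l\le2L,\ l\nmid qM}|\lambda(l)|\gg L^{1-\eps}.
\end{equation}

\section{Stationary phase analysis}

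We write ${\rm Var}(w)$ for the supremum of $|w|$ plus the total variation of $w$.

\begin{Lemma}\label{real}
Let $w$ be supported in an interval on which $\phi'=tP/R$. Here $P,R$ are real polynomials of degrees at most $2$ and $3$, and $0<|R|\ll R_0$ on the interval. If the discriminant $\mathfrak d$ of $P$, viewed as a quadratic, is nonzero, then
\[
\int w(\xi)e^{i\phi(\xi)}d\xi\ll{\rm Var}(w)(R_0/t)^{1/2}|\mathfrak d|^{-1/4}.
\]
\end{Lemma}
\begin{proof}
Factoring $P$ shows that the set where $|P|\le\delta$ has measure $O(\delta|\mathfrak d|^{-1/2})$. The rest of the interval is a union of $O(1)$ intervals on which $\phi'$ is monotone and $|\phi'|\gg t\delta/R_0$. Use the first derivative test there, and optimize $\delta$.
\end{proof}

In the rest of this section $\chi$ is primitive modulo $p^e$. For $p\nmid AD-BC$ put
\[
\CC(A,B,C,D)=\sum_{u\bmod p^e}\chi(u(Cu+A))\overline\chi(Du+B),\qquad P(u)=CDu^2+2BCu+AB .
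\]
The discriminant of $P$ is $-4BC(AD-BC)$.

\begin{Lemma}\label{padic}
We have
\[
\CC(A,B,C,D)\ll p^{e/2}(A,D,p^e)^{1/2}(B,C,p^e)^{1/2}.
\]
Let $p^j=(B,C,p^e)$ and $1\le\sigma\le(e-j)/2$. The part of the sum with $u\equiv u_0\bmod p^\sigma$ obeys the same bound, and it vanishes unless $p^{j+\sigma}\mid P(u_0)$.
\end{Lemma}
\begin{proof}
Let $R(u)=u(Cu+A)/(Du+B)$. The case $j=e$ is trivial, and so is the case $e=1$, $p\mid(A,D)$. In the other cases with $e=1$, the function $R$ has a simple zero or pole modulo $p$, and Weil's bound applies. If $j\ge1$, then
\[
R(u)=\frac AD\cdot\frac{1+Cu/A}{1+B/(Du)}.
\]
For $j=e-1\ge1$, the sum is therefore $p^{e-1}\chi(A\overline D)$ times a Kloosterman or Ramanujan sum modulo $p$, which is $O(p^{1/2})$.

Now let $\nu=\lfloor(e-j)/2\rfloor\ge1$ and $P_0=p^{-j}P$. For $u$ in the support of the sum, $R(u+z)/R(u)$ lies in $1+p^jz\Z_p[[z]]$, and its linear coefficient is a unit times $P(u)$. Replace $u$ by $u+p^{e-j-\nu}z$ and average over $z\bmod p^\nu$. Since $\chi$ is primitive, only the $u$ with $P_0(u)\equiv0\bmod p^\nu$ survive. These shifts preserve $u$ modulo $p^\sigma$.

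If $p\mid BC/p^{2j}$, then $P_0$ is a nonzero monomial modulo $p$ and has no unit root. Otherwise its discriminant is $4$ times a unit, so it has $O(1)$ roots modulo $p^\nu$. Each contributes at most $p^{e-\nu}$, which suffices if $e-j$ is even or $p=2$. In the remaining case, lift the root to a simple root $u_1\in\Z_p$. Then
\[
R(u_1+p^\nu z)\equiv R(u_1)(1+cp^{e-1}z^2)\bmod p^e
\]
with $c$ a unit, and the Gauss sum in $z$ saves a further $p^{1/2}$.
\end{proof}

\begin{Lemma}\label{deligne}
Let $e=1$. Put $K_p(m,n)=p^{-1/2}\CC(1,n\overline m,1,1)$ if $p\nmid mn$, and $K_p(m,n)=0$ otherwise. If $m_1,m_2,n_1,n_2$ are distinct modulo $p$, then for every $b$,
\[
\sum_{z\bmod p}K_{11}(z)\overline{K_{21}(z)}K_{22}(z)\overline{K_{12}(z)}\,e(bz/p)\ll p^{1/2},\qquad K_{ij}(z)=K_p(m_i+z,n_j+z).
\]
\end{Lemma}
\begin{proof}
We have $\CC(1,\kappa,1,1)=\sum_{uu'=\kappa}\chi(1-u)\overline\chi(1-u')$. Up to a constant of modulus $p^{1/2}$, this is the trace function of the hypergeometric sheaf with characters $(1,1;\chi,\overline\chi)$, normalized to have weight $0$. By \cite[Theorem 8.4.2]{Katz}, that sheaf is lisse of rank $2$ outside $\{0,1,\infty\}$, tame, pure and geometrically irreducible. Its monodromy at $0$ is a nontrivial unipotent, and its monodromy at $\infty$ is not scalar. So its geometric monodromy group contains ${\rm SL}_2$.

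Let $\mathcal F_{ij}$ be its pullback under $z\mapsto(n_j+z)/(m_i+z)$. The finite singularities of ${\rm Ad}\,\mathcal F_{ij}$ are exactly $-m_i$ and $-n_j$. Hence no $\mathcal F_{ij}$ is a rank one twist of another, or of the dual of another. By the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{Katz}, the monodromy group of $\bigoplus\mathcal F_{ij}$ contains ${\rm SL}_2^4$. The summand is therefore the trace function of a geometrically irreducible sheaf of rank $16$, weight $0$ and bounded conductor. Deligne's theorem \cite{Del} gives the bound.
\end{proof}

\section{The set up}

We may assume that $Q$ is large and that $N\ge Q^{1/2}$, since $S(N)\ll N$. After replacing $L$ by $LQ^\eps$, we may also use \eqref{amp}.

\subsection{The sum as a period}
Fix a smooth real function $U$, supported in $[1/3,2]$ and equal to $1$ on $[1/2,1]$. Put
\[
\Omega(y)=t^{1/2}\int_0^\infty\eta^{it}e^{-it\eta}U(\eta/y)\frac{d\eta}{\eta}.
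\]
By stationary phase, $|\Omega|\asymp1$ and $\Omega^{(j)}\ll_j1$ on $[1,2]$ when $t\ge t_0$. Choose $F\in\pi$ with $W_F(y)=y^{1/2}V(y)/\Omega(y)$. Define a measure $\mu$ on $G$ by
\[
\int H\,d\mu=\Big(\frac tq\Big)^{1/2}\sum_{u=1}^{q}\overline\chi(u)\int_0^\infty\eta^{it}U(\eta)\,
H\Big(\mathbf n\Big(\frac uq-\frac{t\eta}{2\pi N}\Big)\mathbf a\Big(\frac1N\Big)\Big)\frac{d\eta}\eta .
\]
Inserting \eqref{fourier} and evaluating the Gauss sum, we find $|\int F\,d\mu|=|S(N)|N^{-1/2}$.

\subsection{Amplification}
Take one of the pairs $(\varphi,F')$ from Lemma \ref{smoothing}, and set
\[
\Phi(g)=\int\varphi(x^{-1}g)d\mu(x),\qquad \mathcal P(g)=\sum_{\gamma\in\Gamma}\overline{\psi(d)\Phi(\gamma g)}.
\]
By unfolding, this pair contributes $\int_GF'\Phi=\langle F',\mathcal P\rangle$ to $\int F\,d\mu$. Inner products are now taken on $\Gamma\backslash G$, so $\|F'\|^2\ll q^{1+\eps}/r$.

Let $\CA=\sum x_lT_l$, summed over the primes in \eqref{amp}, where $|x_l|=1$ and $x_l\lambda(l)=|\lambda(l)|$. Then
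\[
L^{1-\eps}|\langle F',\mathcal P\rangle|\ll|\langle\CA F',\mathcal P\rangle|\le\|F'\|\,\|\CA^*\mathcal P\|.
\]
So, for one of the eight pairs,
\begin{equation}\label{start}
\frac{|S(N)|^2}{N}\ll\frac{Q^\eps q}{rL^2}\langle\CA\CA^*\mathcal P,\mathcal P\rangle .
\end{equation}
The operator $\CA\CA^*$ is $O(L)$ times the identity, plus a combination of the $T_y$, $L^2\le y\le4L^2$, with coefficients bounded by $2$. We shall prove the following estimate.

\begin{Lemma}\label{geom}
Let $1\le Y\le Q$, and let $|\alpha_y|\le1$ be supported on the $y\in[Y,4Y]$ prime to $qM$. Then
\[
\sum_y\alpha_y\langle T_y\mathcal P,\mathcal P\rangle\ll Q^\eps K\big(Y^{1/2}+QX^{-3/2}Y^{5/4}\Theta(Y)^{1/4}\big).
\]
\end{Lemma}

Since $Kq/r=X$, Proposition \ref{main prop} follows from \eqref{start} and this lemma with $Y=1$ and $Y=L^2$.

\subsection{The determinant equation}
Unfolding once more,
\[
\langle T_y\mathcal P,\mathcal P\rangle=y^{-1/2}\sum_{\gamma\in\Gamma(y)}\psi(a)\iint k(x^{-1}\gamma x')\,d\overline\mu(x)\,d\mu(x').
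\]
Let $x$ and $x'$ have parameters $(u,\eta)$ and $(u',\eta')$. We have
\[
\mathbf n(-u/q)\,\gamma\,\mathbf n(u'/q)=\frac1r\begin{pmatrix}A&B/q\\ qC&D\end{pmatrix},
\]
where
\[
C=rc/q,\quad A=ra-uC,\quad D=rd+u'C,\quad B=qrb+r(au'-ud)-uu'C .
\]
Thus $\fm=\mat ABCD$ is an integer matrix with $\det\fm=r^2y$ and $M\mid C$. Conversely, such a matrix comes from an element of $\Gamma(y)$ exactly when
\begin{equation}\label{cong}
A+uC\equiv D-u'C\equiv0\bmod r,\qquad B+uD\equiv u'(A+uC)\bmod qr .
\end{equation}
Let $\CK_r(\fm)$ be the sum of $\chi(u)\overline\chi(u')$ over the solutions $u,u'\bmod q$ of \eqref{cong}.

Put $t'=t/2\pi$ and $\vartheta=t'q/N$, and define
\[
(A_*,B_*,C_*,D_*)=(A,\ B/\vartheta,\ \vartheta C,\ D)/\sqrt{\det\fm}.
\]
The element $x^{-1}\gamma x'$ of $G$ is
\[
\begin{pmatrix}a_1&t'(a_2-\eta'a_1)\\ C_*/t'&D_*-\eta'C_*\end{pmatrix},\qquad a_1=A_*+\eta C_*,\quad a_2=B_*+\eta D_* .
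\]
Replace the variable $\eta'$ by the upper right entry $b_1$. Then
\[
|d\eta'|=\frac{|db_1|}{t'a_1},\qquad \eta'^{\,it}=\Big(\frac{a_2}{a_1}\Big)^{it}\Big(1-\frac{b_1}{t'a_2}\Big)^{it},
\]
and the last factor has bounded derivatives. Since $k$ is admissible, integration over $b_1$ gives
\begin{equation}\label{det}
\langle T_y\mathcal P,\mathcal P\rangle=\frac1{qy^{1/2}}\sum_{\det\fm=r^2y,\ M\mid C}\psi(A\overline r)\,\CK_r(\fm)\,\CI(\fm),
\end{equation}
with
\begin{equation}\label{I}
\CI(\fm)=K\int_0^\infty\Big(\frac{a_2}{\eta a_1}\Big)^{it}w\Big(\eta,a_1,a_2,\frac{KC_*}t\Big)\frac{d\eta}\eta .
\end{equation}
Here $w$ is independent of $\fm$ and has $C^{10}$-norm $O(1)$. On its support the first three variables are positive and $\asymp1$, and the fourth is $O(1)$. Since also $D_*-\eta'C_*\asymp1$, we see that $\CI(\fm)\neq0$ implies
\begin{equation}\label{supp}
1+|A_*|\asymp1+|B_*|\asymp1+|C_*|\asymp1+|D_*|\ll t^{1/3}.
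\end{equation}

Let $r_0=(A,B,C,D,r)$ and $s=r/r_0$. Then $\CK_r(\fm)=\CK_s(\fm/r_0)$ and $\CI(\fm)=\CI(\fm/r_0)$. There are $O(q^\eps)$ choices of $r_0$. We fix one, and from now on write $\fm$ for $\fm/r_0$. Thus
\[
m=AD,\qquad n=BC,\qquad m-n=s^2y .
\]
If $p\mid s$ and $\CK_s(\fm)\ne0$, then \eqref{cong} shows that the four entries are unit multiples of one another modulo $p$. So the condition that the entries have no common factor with $s$ may be replaced by $(ABCD,s)=1$.

\section{Analysis of $\CK_s(\fm)$ and $\CI(\fm)$}

By the Chinese remainder theorem, $\CK_s(\fm)$ is a product of factors $\CK_{(p)}$, one for each $p^e\|q$. We write $\chi_p$ for the component of $\chi$ at $p$. If $p\nmid s$, then $\CK_{(p)}=\CC(A,B,C,D)$, formed with $\chi_p$.

\subsection{The terms with $mn=0$}
These occur only for $s=1$.

Suppose $n=0$. There are $O(Q^\eps)$ pairs with $AD=y$, and on the support of \eqref{I} we have $A_*,D_*\asymp1$ and $B_*,C_*\ll1$. The sum $\sum_u\chi(u)\overline\chi(u+b)$ is the Ramanujan sum $c_q(b)$. Hence $|\CK_1(\fm)|\le(B,q)$ if $C=0$, and, after inverting $u$, $|\CK_1(\fm)|\le(C,q)$ if $B=0$. The first derivative test gives $\CI(\fm)\ll K(1+t|B_*|+t|C_*|)^{-1}$. So these terms contribute
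\[
\ll Q^\eps K\Big(\frac1{y^{1/2}}+\frac{\vartheta+\vartheta^{-1}}{qt}\Big)\ll Q^\eps K\Big(\frac1{y^{1/2}}+\frac1N\Big)
\]
to \eqref{det}.

Suppose $m=0$. Then $BC=-y$, one of $A,D$ is zero, and the other is $O(y^{1/2})$ by \eqref{supp}. The derivative of the phase in \eqref{I} is
\[
-t\,\frac{C_*D_*\eta^2+2B_*C_*\eta+A_*B_*}{\eta a_1a_2},
\]
and the numerator has discriminant $4$. Lemmas \ref{real} and \ref{padic} give $\CI(\fm)\ll Kt^{-1/2}$ and $\CK_1(\fm)\ll q^{1/2+\eps}(A,D,q)^{1/2}$. The contribution to \eqref{det} is $\ll Q^\eps K(y^{-1/2}+Q^{-1/2})$.

Since $N\ge Q^{1/2}\ge Y^{1/2}$, summing over $y$ gives the first term of Lemma \ref{geom}. We assume from now on that $mn\ne0$.

\subsection{The character sum}

\begin{Lemma}\label{local}
Let $p^e\|q$ and $p^v\|s$, where $v\ge0$. Then $\CK_{(p)}$ is a sum of $O(e)$ expressions
\[
p^{(e-v)/2}\beta_p(A,D)\gamma_p(B,C)K_p(m,n),
\]
with $|\beta_p|\le(A,D,p^e)^{1/2}$, $|\gamma_p|\le(B,C,p^e)^{1/2}$ and $K_p\ll1$. Moreover:
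\begin{enumerate}
\item There is a power of $p$, independent of $y$, that is a period of $m\mapsto K_p(m,m-s^2y)$. This function is supported on at most $p^{e-v}$ classes modulo that period.
\item If $e=1$ and $v=0$, then $K_p$ is the function of Lemma \ref{deligne}, or it is supported on $p\mid m$, or it is supported on $p\mid n$.
\item Let $p$ be odd, $v\ge1$ and $\sigma=e-3v\in\{1,2\}$. Put $\omega=(m-n)p^{-2v}\overline m$. Then $K_p$ is supported on $p\nmid m$, and $K_p=\sum_\delta K_{p,\delta}$, where $\delta$ runs over the solutions of $\delta^2\equiv-\omega\bmod p^\sigma$. We have $K_{p,\delta}\ll1$ and
\[
K_{p,\delta}(m+p^{2v}z,n+p^{2v}z)=e(-\theta\delta\overline mz/p^\sigma)K_{p,\delta}(m,n)\qquad(z\in\Z),
\]
where $\theta$ is a unit depending only on $\chi_p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose first that $v\ge1$, so that $p\nmid ABCD$. Write $A+uC=p^vAa$ and $D-u'C=p^vDd$, with $a,d$ modulo $p^{e-v}$. After multiplication by $C$, the last congruence in \eqref{cong} becomes $ad\equiv\omega\bmod p^{e-v}$. Therefore
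\begin{equation}\label{Kp}
\CK_{(p)}=\chi_p(-A\overline D)\sum_{ad\equiv\omega\bmod p^{e-v}}\chi_p(1-p^va)\overline\chi_p(1-p^vd).
\end{equation}
If $v=e$, the sum is $1$ and we take $K_p=1$. Otherwise the sum is $p^{-v}\CC(1,-p^v\omega,-p^v,1)$, which is $O(p^{(e-v)/2})$ by Lemma \ref{padic}. We take $K_p$ to be the sum divided by $p^{(e-v)/2}$ when $p\nmid m$, and zero when $p\mid m$. This gives (1).

For (3), let $K_{p,\delta}$ be the part of $K_p$ with $d/(1-p^vd)\equiv\delta\bmod p^\sigma$. Since $\sigma\le(e-v)/2$, Lemma \ref{padic} shows that it is $O(1)$, and that it vanishes unless $a+d\equiv2p^vad\bmod p^\sigma$. As $\sigma\le2v$, this congruence gives
\[
\omega\equiv ad\equiv-d^2/(1-2p^vd)\equiv-\delta^2\bmod p^\sigma .
\]
Now shift $m$ and $n$ by $p^{2v}z$, keeping $a$ fixed. Since $4v\ge e-v$, this multiplies $d$ by $1-p^{2v}z\overline m$ modulo $p^{e-v}$. It therefore multiplies $1-p^vd$ by $1+p^{e-\sigma}\delta\overline mz$ modulo $p^e$. Finally, $\chi_p(1+p^{e-\sigma}x)=e(\theta x/p^\sigma)$ for a unit $\theta$, because $\chi_p$ is primitive.

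Now let $v=0$. For units $\lambda_1,\lambda_2,\lambda_3$ we have
\[
\CC(\lambda_1A,\lambda_2B,\lambda_1\lambda_3C,\lambda_2\lambda_3D)=\chi_p(\lambda_1\overline{\lambda_2\lambda_3})\,\CC(A,B,C,D).
\]
Such a substitution preserves $n/m$, and it can multiply any three entries by prescribed units. If $p\nmid mn$, we get $\CK_{(p)}=\chi_p(A\overline D)\CC(1,n\overline m,1,1)$.

If $p\mid n$, then $A$ and $D$ are units. Split into cases according to $p^j=(B,C,p^e)$ and, when $j<e$, according to whether $p^j\|C$. For $j<e$, normalize $A$ and $D$ to $1$, and one of $B,C$ to $p^j$. The remaining entry becomes $np^{-j}\overline m$. The character value that comes out is a function of $(A,D)$ times a function of $(B,C)$. The normalized sum is $O(p^{(e+j)/2})$ by Lemma \ref{padic}. We put the factor $p^{j/2}$ and the conditions defining the case into $\gamma_p$. We obtain a function $K_p$ of period $p^{e+j}$, which we extend by zero outside the set where $p\mid n$ and $p^{2j}\mid n$. For $j=e$ the normalized sum is constant, and we take $K_p$ to be a multiple of $1_{p\mid n}$. The case $p\mid m$ is the same with the two pairs of entries exchanged. This proves (1) and (2).
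\end{proof}

\subsection{The integral}
Restrict each of $A,B,C,D$ to a dyadic interval of fixed sign. There are $O(Q^\eps)$ such boxes. In a box we have $|A_*|\asymp A_0$, \dots, $|D_*|\asymp D_0$, say. Put
\[
\rho=1+C_0\ll t^{1/3},\qquad \CN=\rho^2s^2Y .
\]
By \eqref{supp}, $A_0,B_0,D_0\ll\rho$. The products $m$ and $n$ lie in intervals $I_1$ and $I_2$ on which $|m|\asymp A_0D_0s^2Y$ and $|n|\asymp B_0C_0s^2Y$. In particular $m,n\ll\CN$.

\begin{Lemma}\label{arch}
In such a box, $\CI(\fm)$ is an integral, against a measure of total mass $O(1)$, of expressions
\[
Kt^{-1/2}(B_0C_0)^{-1/4}\alpha_\infty(y)\beta_\infty(A,D)\gamma_\infty(B,C)\CJ(m,n).
\]
The four functions are bounded by $1$, and $\CJ$ is supported on $I_1\times I_2$. For each $y\in[Y,4Y]$, the function $m\mapsto\CJ(m,m-s^2y)$ has ${\rm Var}\ll t/\rho$.
\end{Lemma}
\begin{proof}
Put $\kappa=n/m$ and $\xi=\eta C_*/A_*$. Then
\[
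\eta=\frac{A_*}{C_*}\xi,\qquad a_1=A_*(1+\xi),\qquad a_2=\frac{A_*D_*}{C_*}(\xi+\kappa).
\]
So in \eqref{I} we may insert smooth cutoffs $\omega_1(\xi)\omega_2(1+\xi)\omega_3(\xi+\kappa)$, depending only on the box, which fix the signs of their arguments and impose
\[
|\xi|\asymp C_0/A_0,\qquad|1+\xi|\asymp1/A_0,\qquad|\xi+\kappa|\asymp C_0/(A_0D_0).
\]
Regard $w$ as a compactly supported function of $\eta$, $a_1$, $a_2$, $y/Y$ and $K\vartheta C/(tsY^{1/2})$. Apply Mellin inversion in the first four variables and Fourier inversion in the last. The transform is $O((1+|\tau|)^{-10})$ for $\tau\in\R^5$. Apart from the factor $K$ and unimodular functions of the single variables $y,A,C,D$, we are left with
\[
J(\kappa)=\int|\xi|^{i(\tau_1-t)}|1+\xi|^{i(\tau_2-t)}|\xi+\kappa|^{i(\tau_3+t)}\omega_1(\xi)\omega_2(1+\xi)\omega_3(\xi+\kappa)\frac{d\xi}{|\xi|}.
\]
Treat the factors involving $\tau$ as part of the amplitude. The phase then has derivative
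\[
-t\,\frac{\xi^2+2\kappa\xi+\kappa}{\xi(1+\xi)(\xi+\kappa)}.
\]
Let $m\in I_1$ be real, with $n=m-s^2y\in I_2$. Then $|\kappa|\asymp B_0C_0/(A_0D_0)$ and $|1-\kappa|\asymp1/(A_0D_0)$. Lemma \ref{real}, with $\mathfrak d=4\kappa(\kappa-1)$ and $R_0=C_0^2/(A_0^3D_0)$, gives
\[
J(\kappa)\ll J_0:=(1+|\tau|)^2t^{-1/2}(B_0C_0)^{-1/4}.
\]
Differentiating under the integral and using the same lemma gives $J'(\kappa)\ll J_0\,tA_0D_0/C_0$. As $m$ varies, $\kappa$ moves monotonically through an interval of length $O(\min(B_0C_0,1)/(A_0D_0))$. So the total variation of $J$ is
\[
\ll J_0\,t\min(B_0,1/C_0)\ll J_0\,t/\rho .
\]
Take $\CJ$ to be a small constant multiple of $J(n/m)/J_0$ on $I_1\times I_2$.
\end{proof}

\section{Cauchy--Schwarz and completion}

By \eqref{det} and Lemmas \ref{local} and \ref{arch}, the terms with $mn\ne0$ contribute to the sum in Lemma \ref{geom} at most $Q^\eps$ times a supremum of expressions
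\begin{equation}\label{reduced}
\frac{K}{(QsY)^{1/2}(B_0C_0)^{1/4}}\Big|\sum_{m,n}\beta_m\gamma_n\CM(m,n)\Big|,\qquad
\CM(m,n)=\alpha'_{(m-n)/s^2}\,\CJ(m,n)\prod_{p\mid q}K_p(m,n).
\end{equation}
Here $|\alpha'_y|\le|\alpha_y|$, and $\alpha'$ vanishes off the integers. The coefficients $\beta_m$ and $\gamma_n$ are sums over the factorizations $m=AD$ and $n=BC$. They are supported on $I_1$ and $I_2$. We have $\beta_m\ll Q^\eps\sum_{d\mid q,\,d^2\mid m}d^{1/2}$, and likewise for $\gamma_n$. Hence
\begin{equation}\label{norms}
\|\beta\|_4^4\ll Q^\eps\CN,\qquad\|\gamma\|_2^2\ll Q^\eps B_0C_0s^2Y .
\end{equation}

\subsection{Two applications of Cauchy--Schwarz}
We apply Lemma \ref{CS}, with $H\ll Y$. In $\CT$ write
\[
m_1=m,\qquad m_2=m+s^2h,\qquad n_1=m-s^2y,\qquad n_2=m-s^2(y+h').
\]
The four values of $\alpha'$ are then taken at
\[
(y_1,y_2,y_3,y_4)=(y,\ y+h,\ y+h+h',\ y+h').
\]
These do not depend on $m$, and we may assume that they lie in $[Y,4Y]$ and are prime to $q$. Thus
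\[
\CT\le\sum_{y,h,h'\ll Y}|\Sigma(y,h,h')|,\qquad\Sigma(y,h,h')=\sum_mW(m)\prod_{p\mid q}F_p(m),
\]
where $W$ and $F_p$ are the fourfold products formed from $\CJ$ and $K_p$. The function $W$ is bounded by $1$, is supported on $m\ll\CN$, and has ${\rm Var}(W)\ll t/\rho$.

The terms with $hh'=0$ contribute $O(Q^\eps Y^2\CN)$ to $\CT$. Assume now that $hh'\ne0$.

\subsection{Splitting into progressions}
Let $\Delta'$ be the largest divisor of $\Delta$ prime to $2r_0$. Since $\Delta$ is cube-free, $\Delta/\Delta'\le4r_0^2$. Part (3) of Lemma \ref{local} applies at every prime dividing $\Delta'$, with $p^\sigma\|\Delta'$. Part (2) applies at every prime dividing $X_1$.

At each $p\mid\Delta'$, fix $m$ modulo $p^{2v}$, and fix the roots $\delta_1,\dots,\delta_4$ in the four factors of $F_p$. At each $p\mid q$ with $p\nmid X_1\Delta'$, fix $m$ in one of the classes of Lemma \ref{local}(1). Call the set of these data a \emph{choice}. Put
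\[
Z=\prod_{p\mid\Delta'}p^{2v}\prod_{p\mid q,\ p\nmid X_1\Delta'}p^{e-v}=\frac q{sX_1\Delta'}.
\]
A choice confines $m$ to a progression $m_0+q'z$, $z\in\Z$, where $q'$ is independent of the choice and prime to $X_1$. On this progression, the corresponding part of $\prod_{p\nmid X_1}F_p$ equals $c\,e(bz/\Delta')$, where $c\ll q^\eps$. We call $b\bmod\Delta'$ the \emph{frequency} of the choice.

\begin{Lemma}\label{freq}
The number of choices with frequency $b$ is $O(q^\eps Z(b,\Delta')/\Delta')$. The frequency $0$ occurs only if $\Delta'\mid hh'$.
\end{Lemma}
\begin{proof}
Work modulo $p^\sigma\|\Delta'$. We have $m_1\equiv m_2\equiv m$. For fixed units $c_1$ and $c_2$,
\[
\delta_i^2\equiv c_1y_i\overline m,\qquad b\equiv c_2(\delta_1-\delta_2+\delta_3-\delta_4)\overline m .
\]
The units $\lambda$ act freely on the solutions of the first four congruences by $(m,\delta_i)\mapsto(\lambda^{-2}m,\lambda\delta_i)$. Each $m$ has at most $16$ solutions, so there are at most $16$ orbits. The action multiplies $b$ by $\lambda^3$. Hence each orbit contains at most $3(b,p^\sigma)$ points with a given $b$. Each class of $m$ has $p^{2v-\sigma}$ lifts modulo $p^{2v}$. Multiplying over the primes gives the first claim.

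If $b\equiv0$, then $\delta_1+\delta_3\equiv\delta_2+\delta_4$. Also $\delta_1^2+\delta_3^2\equiv\delta_2^2+\delta_4^2$, because $y_1+y_3=y_2+y_4$. As $p$ is odd, $\delta_1\delta_3\equiv\delta_2\delta_4$, and so $(\delta_1-\delta_2)(\delta_1-\delta_4)\equiv0$. Multiplying by $(\delta_1+\delta_2)(\delta_1+\delta_4)$ gives $hh'\equiv0$.
\end{proof}

Next expand $\prod_{p\mid X_1}F_p(m_0+q'z)$ in the characters $e(jz/X_1)$. At a prime not dividing $hh'$, we use Lemmas \ref{deligne} and \ref{local}(2); at the other primes we use the trivial bound. Every coefficient is then $O(q^\eps X_1^{-1/2}(hh',X_1)^{1/2})$. Therefore
\begin{equation}\label{completed}
\Sigma(y,h,h')\ll q^\eps\frac{(hh',X_1)^{1/2}}{X_1^{1/2}}\sum_{\rm choices}\ \sum_{j\bmod X_1}
\Big|\sum_zW(m_0+q'z)\,e\Big(\Big(\frac b{\Delta'}+\frac j{X_1}\Big)z\Big)\Big| .
\end{equation}
Since $(\Delta',X_1)=1$, the number $b/\Delta'+j/X_1$ is an integer only for $b=j=0$.

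\subsection{Contribution of the zero frequency}
Each integer $m$ belongs to the progressions of $O(q^\eps)$ choices. So the terms with $b=j=0$ contribute $O(q^\eps\CN)$ to the double sum in \eqref{completed}, and they occur only if $\Delta'\mid hh'$. By the divisor bound,
\[
\sum_{\substack{0<|h|,|h'|\ll Y\\ \Delta'\mid hh'}}(hh',X_1)^{1/2}\ll\frac{Q^\eps Y^2}{\Delta'}.
\]
Their contribution to $\CT$ is thus $O(Q^\eps Y^3\CN/(\Delta'X_1^{1/2}))$.

\subsection{Contribution of the nonzero frequencies}
Let $\|x\|$ be the distance from $x$ to $\Z$. By partial summation, the sum over $z$ in \eqref{completed} is
\[
\ll\frac t\rho\,\Big\|\frac b{\Delta'}+\frac j{X_1}\Big\|^{-1}.
\]
For $b\ne0$, the sum of this over $j$ is $O(Q^\eps(t/\rho)X_1\|bX_1/\Delta'\|^{-1})$. For $b=0$, the sum over $j\ne0$ is $O(Q^\eps(t/\rho)X_1)$. Now
\[
\sum_{b\not\equiv0\bmod\Delta'}\frac{(b,\Delta')}{\Delta'\,\|bX_1/\Delta'\|}\ll\sum_{1\le b<\Delta'}\frac{(b,\Delta')}{b}\ll q^\eps .
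\]
By Lemma \ref{freq}, the nonzero frequencies contribute $O(Q^\eps(t/\rho)ZX_1^{1/2}(hh',X_1)^{1/2})$ to \eqref{completed}. Summing over $y,h,h'$ and adding the earlier contributions, we get
\[
\CT\ll Q^\eps\Big(Y^2\CN+\frac{Y^3\CN}{\Delta'X_1^{1/2}}+\frac t\rho Y^3ZX_1^{1/2}\Big).
\]
From \eqref{param},
\[
Z=r_0q_2^{1/2}r_3^2\frac{\Delta}{\Delta'}\ll\frac{r_0^3r^2}{r_1^2}=\frac{r_0^5s^2}{r_1^2}.
\]
Since $\CN=\rho^2s^2Y$ and $\rho^3\ll t$, it follows that
\begin{equation}\label{Tbound}
\CT\ll Q^\eps\,Y^2\CN\,r_0^5\,t\rho^{-3}\,\Theta(Y).
\end{equation}

Insert \eqref{norms} and \eqref{Tbound} into Lemma \ref{CS}, and use $B_0C_0\ll\rho^2$. The expression \eqref{reduced} is then
\[
\ll Q^\eps\frac{K}{(QsY)^{1/2}}\cdot\rho^{1/2}sY^{1/2}\cdot\CN^{1/2}Y^{3/4}\big(r_0^5t\rho^{-3}\Theta(Y)\big)^{1/4}
=Q^\eps\frac{K}{Q^{1/2}}\,\frac{r^{3/2}}{r_0^{1/4}}\,(t\rho^3)^{1/4}\,Y^{5/4}\Theta(Y)^{1/4}.
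\]
Finally, $r^{3/2}(t\rho^3)^{1/4}\ll(rt^{1/3})^{3/2}=(Q/X)^{3/2}$. This gives the second term of Lemma \ref{geom}, and completes the proofs of Proposition \ref{main prop} and Theorem \ref{main theorem}.

\end{document}
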